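\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=27mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\newcommand{\tE}{\widetilde{\mathbf E}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\be}{\mathbf e}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\CT}{CT}
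\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sh}{sh}
\allowdisplaybreaks

\begin{document}
\title[Elliptic curves and Koornwinder polynomials]{Derived Hall algebras of elliptic curves and Koornwinder polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spherical Hall algebra of the $1$-periodic derived category of an ordinary elliptic curve is the stable limit of the spherical double affine Hecke algebras of type $C^\vee C_n$. It maps onto these algebras in every rank and for all admissible values of the four Askey-Wilson parameters, and the Fourier-Mukai transform induces Sahi's duality. This extends the theorem of Schiffmann and Vasserot from Macdonald polynomials of type A to Koornwinder polynomials. We also give a presentation of the Hall algebra and identify its abelianization with the representation ring of $\mathrm{Spin}(8)$.
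\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Hall algebras and symmetric functions}
The Hall algebra of torsion sheaves at one point of a curve is the ring of symmetric functions with its Hall-Littlewood (HL) basis \cite{Mac95}. Passing to all coherent sheaves on an elliptic curve leads from HL functions to Macdonald polynomials. Burban and Schiffmann \cite{BS12} described the Drinfeld double of the spherical Hall algebra of such a curve. Schiffmann and Vasserot \cite{SV11} proved that it is the stable limit of the spherical double affine Hecke algebras (DAHAs) of $GL_n$, compatibly with the modular group actions.

The Macdonald polynomials of the other classical types are obtained from the Koornwinder polynomials \cite{Ko92}. These have four additional parameters, and are governed by the DAHA of type $C^\vee C_n$ \cite{No95,Sa99}.

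\subsection{Periodic derived Hall algebras}
Chen, Lu and Ruan \cite{CLR25} realized Drinfeld doubles as Hall algebras of $2$-periodic derived categories. For the Jordan quiver they identified the natural basis with double HL functions \cite{CLR26}, and pointed to elliptic curves and DAHAs as the global setting. In period two this setting is of type A.

In period one, the derived Hall algebra of Xu and Chen \cite{XC13} is a central reduction of the $\imath$Hall algebra \cite{CLR22}. Here the Jordan quiver gives the $\imath$HL functions, which deform the universal characters of type C \cite{LRW25}, and the projective line gives the $q$-Onsager algebra \cite{LRW23}. The case of elliptic curves was proposed by Lu and Ruan in the introduction of \cite{LR21}.

\subsection{The goal}
We determine the spherical $1$-periodic Hall algebra of an elliptic curve, and show that it plays for Koornwinder polynomials the role that the elliptic Hall algebra plays in type A. The curve supplies only two of the six Koornwinder parameters. The other four turn out to parametrize the one-dimensional representations of the Hall algebra.

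\subsection{Main results}
Let $X$ be an elliptic curve over $\mathbb F_q$, with Frobenius eigenvalues $\sigma,\bar\sigma$. Let $(q_1,q_2,q_3)$ be any ordering of $(\sigma,\bar\sigma,q^{-1})$, and put $v=\sqrt q$. In the $1$-periodic derived Hall algebra of $X$ consider
\begin{equation}\label{eq:gens}
B_k=v^{-1}\sum_{L\in \mathrm{Pic}^kX}[L]\quad(k\in\Z),\qquad
\Theta_r=v^{-r}\sum_{D\ge0,\ \deg D=r}[\cO_D]\quad(r\ge0).
\end{equation}
The \emph{spherical subalgebra} $\cE_X$ is generated by these elements. In this introduction we assume that $X$ is ordinary.

\begin{mainthm}[Theorem \ref{thm:pres}]
The algebra $\cE_X$ is presented by the Hecke relations \eqref{R1}, the quadratic relations \eqref{R2}, and the cubic relations
\[
\big[B_k,\,[B_{k+1},B_{k-1}]+\kappa\Theta_2\big]=0,\qquad \kappa=(1-q_1)(1-q_2)(1-q_3).
\]
\end{mainthm}

We record the four Askey-Wilson parameters as a point $\xi$ of a maximal torus of $\mathrm{Spin}(8)$. Let $\SH_n^\xi$ be the spherical DAHA of type $C^\vee C_n$ with these parameters, shift $q_1$, and $t=q_2^{-1}$. It is defined whenever the finite Hecke algebra has a symmetrizing idempotent.

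\begin{mainthm}[Theorems \ref{thm:hom}, \ref{thm:faithful}, \ref{thm:onto}]
For all such $n$ and $\xi$ there is a surjective algebra homomorphism
\[
\Phi_n^\xi:\cE_X\longrightarrow\SH^\xi_n .
\]
It sends $B_0$ to the Koornwinder operator, up to a scalar factor and an additive constant. For fixed $\xi$, every nonzero element of $\cE_X$ has nonzero image for all large $n$.
\end{mainthm}

\begin{mainthm}[Proposition \ref{prop:FM}, Theorem \ref{thm:dual}, Corollary \ref{cor:eigen}]
Derived equivalences and dualities of $X$ give an action of $PGL_2(\Z)$ on $\cE_X$. Under the maps $\Phi_n^\xi$, the exchange of rank and degree becomes Sahi's duality, and the twist by a line bundle of degree one becomes conjugation by a Gaussian. The Fourier-Mukai transforms of the $\Theta_r$ act diagonally on Koornwinder polynomials, with explicit eigenvalues.
\end{mainthm}

\begin{mainthm}[Theorem \ref{thm:ab}]
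The abelianization of $\cE_X$ is the complexified representation ring of $\mathrm{Spin}(8)$, and $PGL_2(\Z)$ acts on it by triality.
\end{mainthm}

Theorem A is proved whenever $\sigma^2\ne\bar\sigma^2$; the remaining supersingular curves are not treated. For the algebra defined by the presentation, the homomorphisms of Theorem B are also constructed at parameters which do not come from curves.

We use the known presentation of the ordinary spherical Hall algebra of vector bundles (Theorem \ref{thm:known}) and the basic theory of the DAHA (\S\ref{subsec:DAHA}). Our relations are modelled on the Drinfeld type presentations in \cite{LW21,LRW23}. Our difference operators have the form introduced in \cite{GKLO}, which was adapted to twisted Yangians in \cite{LWW}. Two precedents in rank one are the map from the $q$-Onsager algebra to the Askey-Wilson algebra \cite{Te11} and the $D_4$ symmetry of the spherical DAHA \cite{Ob04}.

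\subsection{Organization}
Section \ref{sec:alg} introduces an algebra $\E$ by generators and relations. Section \ref{sec:Hall} identifies it with $\cE_X$. Section \ref{sec:diff} represents it by difference operators, and Section \ref{sec:DAHA} compares these with the DAHA.

\section{A Drinfeld type presentation}\label{sec:alg}

In this section we define $\E$ and prove two lemmas on its cubic relation. All algebras are over $\C$. We fix $q_1,q_2,q_3\in\C^\times$ with $q_1q_2q_3=1$, none of which is a root of unity.

\subsection{Generators and relations}
Put
\[
\kappa_r=\prod_{i=1}^3(1-q_i^r),\qquad \kappa=\kappa_1,\qquad g(z,w)=\prod_{i=1}^3(w-q_iz).
\]
Given elements $B_k$ $(k\in\Z)$ of an algebra, we define $B[f]$ for Laurent polynomials $f$ in $m$ variables by linearity and $B[z_1^{k_1}\cdots z_m^{k_m}]=B_{k_1}\cdots B_{k_m}$. We write $\CT_0$ and $\CT_\infty$ for the constant terms of expansions at $z=0$ and $z=\infty$.

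\begin{definition}
Let $\tE$ be the algebra generated by $B_k$ $(k\in\Z)$ and $H_r$ $(r\ge1)$, subject to
\begin{gather}
[H_r,H_l]=0,\qquad [H_r,B_k]=B_{k+r}-B_{k-r},\label{R1}\\
B[gf]=\kappa\CT_0\big(g(z,z^{-1})f(z,z^{-1})\Theta(z)\big)\label{R2}
\end{gather}
for all symmetric Laurent polynomials $f(z,w)$. Here
\begin{equation}\label{eq:exp}
\Theta(z)=\sum_{r\ge0}\Theta_rz^r=\exp\Big(\sum_{r\ge1}\frac{\kappa_r}{r}H_rz^r\Big).
\end{equation}
Let $\E$ be the quotient of $\tE$ by the relations
\begin{equation}\label{R3}
S_k:=\big[B_k,[B_{k+1},B_{k-1}]+\kappa\Theta_2\big]=0\qquad(k\in\Z).
\end{equation}
\end{definition}

Both algebras are generated by $B_0,B_1,\Theta_1,\Theta_2$. Indeed, \eqref{R1} with $r=1$ gives all $B_k$, and \eqref{R2} with $f=z^j+w^j$ gives $\Theta_{j+3}$ for $j\ge0$ by induction. We also note that
\begin{equation}\label{eq:dr}
[H_r,B[f]]=B[d_rf],\qquad d_r=\sum_a(z_a^r-z_a^{-r}).
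\end{equation}

Filter $\tE$ and $\E$ by the number of factors $B_k$. Let $P=\C[H_1,H_2,\dots]$. Let $F=\bigoplus_m F_m$ be the algebra with generators $b_k$ $(k\in\Z)$ of degree one and relations $b[gf]=0$ for symmetric $f$. By \eqref{R1} and \eqref{R2} there are surjections
\begin{equation}\label{eq:gr}
P\otimes F_m\longrightarrow\gr_m\tE,\qquad h\otimes b[f]\mapsto hB[f].
\end{equation}
The ring $R$ of symmetric Laurent polynomials in three variables acts on $F_3$ by $\phi\cdot b[f]=b[\phi f]$. Put $\mathfrak c=[b_0,[b_1,b_{-1}]]$ and $e=z_1z_2z_3$. The class of $S_k$ in $\gr_3\tE$ is the image of $e^k\cdot\mathfrak c$.

\subsection{Wheels}
In this subsection $(q_1,q_2,q_3)$ is an ordering of $(\sigma,\bar\sigma,q^{-1})$, and $\sigma^2\neq\bar\sigma^2$. Recall that $|\sigma|=\sqrt q$. A \emph{wheel} is a set $\{y,\eta y,qy\}$ with $y\in\C^\times$ and $\eta\in\{\sigma,\bar\sigma\}$. Wheels are thus parametrized by the curve $\mathcal W=\C^\times\sqcup\C^\times$.

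\begin{lemma}\label{lem:ann}
If $\phi\in R$ vanishes on all wheels, then $\phi\cdot\mathfrak c=0$.
\end{lemma}

\begin{proof}
Write $g_{ab}=g(z_a,z_b)$ and $m_a=z_a^3/e-1$. Expanding gives
\[
m_3g_{12}+m_1g_{23}+m_2g_{31}=0,\qquad g_{13}+g_{31}=\kappa z_1z_3(z_1+z_3).
\]
The first identity implies $b[m_2g_{31}]=0$. Since $e\cdot\mathfrak c=b[(z_1+z_3)(z_2^2-z_1z_3)]$, the second gives $\kappa e\cdot\mathfrak c=b[g_{13}m_2]$. Put $\rho f=f(z_3,z_1,z_2)$. Applying the relations of $F$ in the first two variables and then in the last two, we get for every $f$
\begin{equation}\label{eq:rot}
b[g_{13}g_{12}f]=-b[g_{12}g_{23}f(z_2,z_1,z_3)]=b[g_{13}g_{23}\,\rho f].
\end{equation}

Up to units, the generators of the ideal $(g_{12},g_{23},g_{31})$ depend only on $z_2/z_1$ and $z_3/z_2$. The ideal is radical because the $q_i$ are distinct, and its zeros are ordered wheels. So it contains $\phi$, and averaging over $\rho$ gives $\phi=g_{12}f+g_{31}\rho f+g_{23}\rho^2f$ for some $f$. Therefore
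\[
b[g_{13}m_2\phi]=b\big[g_{13}(g_{12}m_2f-g_{23}m_1\rho f)\big]+b\big[g_{13}(g_{23}m_2\rho^2f-g_{12}m_3\rho f)\big].
\]
Both terms vanish by \eqref{eq:rot}, since $\rho m_2=m_1$ and $\rho m_3=m_2$.
\end{proof}

We view a finite multiset $Z\subset\C^\times$ as a divisor, and write $Z^{-1}$ for its image under inversion. The numbers $d_r(Z)$, $r\geq1$, determine the divisor $Z-Z^{-1}$.

\begin{lemma}\label{lem:wheel}
\begin{enumerate}
\item The functions $e^{\pm1}$ and $d_r$ $(r\ge1)$ generate $\C[\mathcal W]$.
\item If $Z-Z^{-1}\ne W-W^{-1}$ for every wheel $W$, then some polynomial in the $d_r$ vanishes on all wheels but not on $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The function $e=q\eta y^3$ is a finite unramified map $\mathcal W\to\C^\times$, so it suffices to separate points. Suppose that wheels $W,W'$, with parameters $(y,\eta),(y',\eta')$, have the same values of $e$ and of all $d_r$. Then $|y|=|y'|$ and $W+W'^{-1}=W'+W^{-1}$. We compare the points of largest modulus on the two sides. If $|e|\neq1$ we get $y=y'$. If $|e|=1$ we get $\{qy,1/y'\}=\{qy',1/y\}$, so $y'=\pm y$. The value of $e$ now gives $\eta'=\pm\eta$ with the same sign. The minus sign is impossible as $\sigma\neq-\bar\sigma$.

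(2) On $\mathcal W$ we have $d_2=(1+\eta^2+q^2)y^2-(1+\eta^{-2}+q^{-2})y^{-2}$. Both coefficients are nonzero, since $q^2>q+1$. Hence $\C[\mathcal W]$ is integral over the subalgebra generated by the $d_r$. If (2) failed, evaluation at $Z$ would be a character of this subalgebra. By lying over it would be evaluation at a wheel, a contradiction.
\end{proof}

\section{Derived Hall algebra of an elliptic curve}\label{sec:Hall}

In this section we verify \eqref{R1}, \eqref{R2} and \eqref{R3} in the Hall algebra of $X$, and then show that there are no further relations. The parameters $q_i$ are $\sigma,\bar\sigma,q^{-1}$ in any order.

\subsection{The $1$-periodic derived category}
The orbit category $\cD_1=\cD^b(\operatorname{coh}X)/[1]$ is triangulated \cite{Ke05}. Its isomorphism classes are those of coherent sheaves, and
\[
\Hom_{\cD_1}(M,N)=\Hom(M,N)\oplus\Ext^1(M,N).
\]
The cone of $f=(f_0,f_1)$ is an extension of $\operatorname{Ker}f_0$ by $\operatorname{Coker}f_0$. If $f_0=0$, it is the middle term of $f_1$. The derived Hall algebra $\cH$ has the isomorphism classes as a basis, and the associative product
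\begin{equation}\label{eq:prod}
[M]*[N]=|\Hom_{\cD_1}(M,N)|^{-1/2}\sum_{f\in\Hom_{\cD_1}(M,N)}[\operatorname{Cone}f];
\end{equation}
see \cite{XC13,CLR22}. We use the Drinfeld dual normalization, as in \cite{CLR26}. Keeping only the terms with $f_0=0$ gives the usual twisted Ringel-Hall product, which we denote by $\circ$.

Fourier-Mukai equivalences induce triangle equivalences of $\cD_1$, hence automorphisms of $\cH$. Likewise $R\mathcal{H}om(-,\cO)$ induces an anti-automorphism. It fixes the class of each torsion sheaf, so these classes span a commutative subalgebra $\cH_{\rm tor}$. We define $B_k,\Theta_r\in\cH$ by \eqref{eq:gens} and $H_r\in\cH_{\rm tor}$ by \eqref{eq:exp}. Put $\Theta_r=0$ for $r<0$.

\subsection{Multiplication formulas}

\begin{proposition}\label{prop:mult}
The relations \eqref{R1} hold in $\cH$, and
\begin{equation}\label{eq:wick}
B_k*B_l=B_k\circ B_l+\kappa\,\Theta_{l-k}.
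\end{equation}
\end{proposition}

\begin{proof}
Let $L$ be a line bundle and $D$ an effective divisor. Both $\Ext^1(\cO_D,L)$ and $\Hom(L,\cO_D)$ are free $\cO_D$-modules of rank one. Sorting their elements by the submodule they generate, we obtain
\begin{align*}
[\cO_D]*[L]&=v^{-\deg D}\sum_{0\le E\le D}|\cO_E^\times|\,[L(E)\oplus\cO_{D-E}],\\
[L]*[\cO_D]&=v^{-\deg D}\sum_{0\le E\le D}|\cO_E^\times|\,[L(-E)\oplus\cO_{D-E}].
\end{align*}
The Euler product for $\zeta_X(u)=\frac{(1-\sigma u)(1-\bar\sigma u)}{(1-u)(1-qu)}$ gives
\[
G(u):=\sum_{E\ge0}|\cO_E^\times|(u/q)^{\deg E}=\frac{\zeta_X(u)}{\zeta_X(u/q)}
=\prod_{i=1}^3\frac{1-q_iu}{1-q_i^{-1}u}=\exp\Big(\sum_{r\ge1}\frac{\kappa_r}ru^r\Big).
\]
Define a linear map $M_y$ by $M_y[z^k]=v^{-1}\sum_{\deg L=k}\sum_{D\geq0}(y/q)^{\deg D}[L\oplus\cO_D]$. Then
\[
\Theta(y)*B[f]=M_y[fG(yz)],\qquad B[f]*\Theta(y)=M_y[fG(y/z)].
\]
So conjugation by $\Theta(y)$ sends $B[f]$ to $B[fG(yz)/G(y/z)]$. Taking logarithms yields \eqref{R1}.

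Now let $L,L'$ be line bundles of degrees $k,l$. A nonzero map $f_0:L\to L'$ with divisor $D$ contributes $v^{k-l}[\cO_D]$ to $[L]*[L']$, after summing over $f_1$. Each $D$ of degree $l-k$ comes from $(q-1)|X(\mathbb F_q)|=q\kappa$ triples $(L,L',f_0)$. This proves \eqref{eq:wick}.
\end{proof}

\subsection{The Fourier-Mukai transform}
Let $\theta$ be the automorphism of $\cH$ given by tensoring with a line bundle of degree one. Let $\ep$ be the anti-automorphism given by the Fourier-Mukai transform with Poincar\'e kernel, followed by $R\mathcal{H}om(-,\cO)$. The underlying functors act on (rank, degree) by $(r,d)\mapsto(r,d+r)$ and $(r,d)\mapsto(d,r)$. These two matrices generate $GL_2(\Z)$.

\begin{proposition}\label{prop:FM}
We have $\theta(B_k)=B_{k+1}$, $\theta(\Theta_r)=\Theta_r$ and
\[
\ep(B_0)=\Theta_1,\quad\ep(\Theta_1)=B_0,\quad\ep(B_{\pm1})=B_{\pm1},\quad
\ep(\Theta_2)=\Theta_2+\kappa^{-1}[B_1,B_{-1}].
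\]
The relations \eqref{R3} hold in $\cH$. A word in $\theta^{\pm1},\ep^{\pm1}$ whose matrix is $\pm1$ fixes $\cE_X$ pointwise.
\end{proposition}

\begin{proof}
The formulas for $\theta$ are clear. The elements $vB_k$ and $v\Theta_1$ are the sums of all indecomposable sheaves of class $(1,k)$ and $(0,1)$. This gives the first three formulas for $\ep$.

By \eqref{eq:wick} we have $[B_1,B_{-1}]=U-\kappa\Theta_2$, where $U=B_1\circ B_{-1}-B_{-1}\circ B_1$. The split extensions cancel in $U$. So $U$ involves only middle terms of nonsplit sequences $0\to L'\to M\to L\to0$ with $\deg L=1$ and $\deg L'=-1$. Such an $M$ is semistable, since a line subbundle of positive degree would split the sequence. Thus $U$ and $\ep(\Theta_2)$ involve only semistable bundles of class $(2,0)$, while $\ep(U)$ and $\Theta_2$ involve only torsion sheaves. Since $\ep$ negates $[B_1,B_{-1}]$, we conclude that $U=\kappa\ep(\Theta_2)$.

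Applying $\ep$ to $[\Theta_1,\Theta_2]=0$ now gives $S_0=0$, and applying $\theta^k$ gives $S_k=0$.

A word with matrix $\pm1$ is an automorphism which fixes each $B_k$. It permutes the torsion sheaves of degree $r$ with commutative endomorphism ring. These are the $\cO_D$, so it fixes $\Theta_r$.
\end{proof}

\subsection{The isomorphism}
Let $\Sym$ denote the sum over all permutations of the variables. Define a linear map on each $F_m$ by
\[
\sh(b[f])=\Sym\Big(f\prod_{a<b}\frac{g(z_b,z_a)}{z_a-z_b}\Big).
\]

\begin{theorem}[\cite{Ka97,SV12,Sch12,NSS}]\label{thm:known}
Assume $\sigma\ne\bar\sigma$. Then $b_k\mapsto B_k$ defines a homomorphism $F\to(\cH,\circ)$. Its kernel $J=\bigoplus J_m$ is the kernel of $\sh$. As an ideal, $J$ is generated by $R\cdot\mathfrak c$.
\end{theorem}

The first assertion is the functional equation of \cite{Ka97}, and the second is the shuffle realization of \cite{SV12}. The third is due to Schiffmann \cite{Sch12}; for curves with distinct Weil numbers it is the genus one case of the presentation in \cite{NSS}.

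\begin{theorem}\label{thm:pres}
Assume $\sigma^2\ne\bar\sigma^2$. Then $B_k\mapsto B_k$, $\Theta_r\mapsto\Theta_r$ is an isomorphism $\E\cong\cE_X$, and $\gr_m\E\cong P\otimes F_m/J_m$. Moreover, $\tE\to\E$ is injective on $\tE_{\le2}$.
\end{theorem}

\begin{proof}
Relation \eqref{R2} holds in $\cH$ by \eqref{eq:wick} and Theorem \ref{thm:known}. By Propositions \ref{prop:mult} and \ref{prop:FM} we obtain a surjection $\E\to\cE_X$.

We first check that $P\to\cH_{\rm tor}$ is injective. On $\cH_{\rm tor}$, the products $*$ and $\circ$ agree modulo terms of smaller degree. Discarding all sheaves not supported at the origin is a homomorphism for $\circ$. It sends the $\Theta_r$ to algebraically independent generators of the classical Hall algebra \cite[III]{Mac95}, as required.

Next, let $N$ be a torsion sheaf and $V$ a vector bundle. Then $[N]*[V]$ is a nonzero multiple of $[N\oplus V]$, plus sheaves of the same rank with smaller torsion part. If $V'$ is another bundle, then $[V]*[V']\equiv[V]\circ[V']$ modulo smaller rank. Hence, if we filter $\cH$ by rank, the composite
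\[
P\otimes F_m\longrightarrow\gr_m\tE\longrightarrow\gr_m\E\longrightarrow\gr_m\cH
\]
has kernel $P\otimes J_m$. As $J_m=0$ for $m\le2$, the last assertion follows.

Apply polynomials in the operators $\operatorname{ad}H_r$ to \eqref{R3}. By \eqref{eq:dr}, the element $\phi\cdot\mathfrak c$ maps to zero in $\gr\E$ for all $\phi\in\C[e^{\pm1},d_1,d_2,\dots]$. By Lemmas \ref{lem:ann} and \ref{lem:wheel}(1), these elements exhaust $R\cdot\mathfrak c$. So $J$ maps to zero in $\gr\E$, and $\gr\E\to\gr\cH$ is injective.
\end{proof}

In particular, $\cE_X$ is generated by $B_0,B_1,\Theta_1,\Theta_2$. By Proposition \ref{prop:FM}, it carries an action of $PGL_2(\Z)$, in which matrices of determinant $-1$ reverse products.

\section{Difference operators}\label{sec:diff}

In this section we represent $\E$ by difference operators. The parameters $q_i$ are again arbitrary. Put $t=q_2^{-1}$, and fix $s$ with $s^2=q_1$.

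\subsection{A residue formula}
A maximal torus of $\mathrm{Spin}(8)$ is
\[
\T=\{\xi=(\xi_1,\xi_2,\xi_3,\xi_4;\delta)\in(\C^\times)^5\mid\delta^2=\xi_1\xi_2\xi_3\xi_4\}.
\]
Fix $\xi\in\T$ and $n\ge0$. Let $\mathbb D_n=\C(x_1,\dots,x_n)\rtimes\Z^n$, where $\la\in\Z^n$ acts by $\tau^\la:x_i\mapsto q_1^{\la_i}x_i$. Put $\cX=\{x_1^{\pm1},\dots,x_n^{\pm1}\}$ and $p_r=\sum_{u\in\cX}u^r$. For $u\in\cX$, let $\tau_u$ be the shift in one variable which sends $u$ to $q_1u$, and put $z_u=su$. We add two indices $+$ and $-$, with $z_\pm=\pm1$ and $\tau_\pm=1$.

For a rational function $\Xi$ with at most simple poles in $\C^\times$, let $\res_y\Xi$ be the value of $(1-z/y)\Xi(z)$ at $z=y$. The residue theorem reads
\begin{equation}\label{eq:res}
\sum_{y\in\C^\times}\res_y\Xi=\CT_0\Xi-\CT_\infty\Xi .
\end{equation}
Put $\beta=(1-q_3)\delta^{-1}t^{-n}$ and
\begin{align*}
V(z)&=\beta\,\frac{\prod_{j=1}^4(1+\xi_jz)}{(1-z^2)(1-q_3z^2)}\prod_{u\in\cX}\frac{1-tzu/s}{1-zu/s},\qquad V_u=\res_{z_u}V,\\
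\Theta^\xi(z;x)&=\frac{\prod_{j=1}^4(1+\xi_jz)(1+\xi_j^{-1}z)}{(1-z^2)\prod_{i=1}^3(1-q_iz^2)}
\prod_{u\in\cX}\frac{(1-q_2szu)(1-q_3szu)}{(1-szu)(1-zu/s)} .
\end{align*}

\begin{theorem}\label{thm:hom}
There is an algebra homomorphism $\Phi=\Phi_n^\xi:\E\to\mathbb D_n$ with
\[
\Phi(B_k)=\sum_{u\in\cX\cup\{+,-\}}z_u^k\,V_u\,\tau_u,\qquad \Phi(\Theta(z))=\Theta^\xi(z;x),
\]
where the last function is expanded at $z=0$.
\end{theorem}

\subsection{The proof of Theorem \ref{thm:hom}}
We verify the three families of relations in turn.

\emph{The Hecke relations.} Taking logarithms gives
\begin{equation}\label{eq:Hr}
\Phi(H_r)=\frac{p_r}{s^{-r}-s^r}+\text{constant}.
\end{equation}
For every index $u$ we have $\tau_u(p_r)-p_r=(s^r-s^{-r})(z_u^r-z_u^{-r})$. This proves \eqref{R1}.

\emph{The quadratic relations.} Put
\[
\omega(y)=\frac{(1-y)(1-q_3y)}{(1-y/q_1)(1-y/q_2)},\qquad
\gamma=\lim_{y\to1}\frac{1-y}{\omega(y)}.
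\]
The product formulas give
\begin{gather}
\tau_u(V(w))=V(w)\frac{\omega(w/z_u)}{\omega(wz_u)},\qquad
\gamma\,\omega(z^{-2})V(z)V(z^{-1})=\kappa\,\Theta^\xi(z;x),\label{eq:V}\\
g(z,w)\,\omega(w/z)=q_1q_2(z-w)(z-q_3w)(w-q_3z).\label{eq:anti}
\end{gather}
Note that \eqref{eq:anti} is antisymmetric in $z,w$. For symmetric $f$, consider
\[
\Xi(z)=\kappa\,g(z,z^{-1})f(z,z^{-1})\Theta^\xi(z;x).
\]
Since $g(z,z^{-1})=z^{-3}\prod_i(1-q_iz^2)$, its poles in $\C^\times$ are simple and lie among the $z_u^{\pm1}$. By \eqref{eq:V} and \eqref{eq:anti} we have $\Xi(z^{-1})=-\Xi(z)$. Hence $\res_{1/y}\Xi=\res_y\Xi$ and $\CT_\infty\Xi=-\CT_0\Xi$.

The left side of \eqref{R2} is sent to
\[
\sum_{u,u'}(gf)\big(z_u,\tau_u(z_{u'})\big)\,V_u\,\tau_u(V_{u'})\,\tau_u\tau_{u'}.
\]
There are four kinds of terms.
\begin{itemize}
\item If $u'=u\in\cX$, the term vanishes because $g(z,q_1z)=0$.
\item If $u'=u^{-1}\in\cX$, then $\tau_u(z_{u'})=z_u^{-1}$, and \eqref{eq:V} gives $\tau_u(V_{u'})=\gamma\,\omega(z_u^{-2})V(z_u^{-1})$. The term is $\res_{z_u}\Xi$.
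\item If $u'=u=\pm$, the term is $\frac12\res_{\pm1}\Xi$, because $\gamma\,\omega(z^{-2})V(z^{-1})$ takes the value $2V_\pm$ at $z=\pm1$.
\item Otherwise $\tau_u(z_{u'})=z_{u'}$ and $\tau_u(V_{u'})=V_{u'}\,\omega(z_{u'}/z_u)/\omega(z_uz_{u'})$. The terms $(u,u')$ and $(u',u)$ cancel by \eqref{eq:anti}.
\end{itemize}
The total is $\frac12\sum_y\res_y\Xi=\CT_0\Xi$, which proves \eqref{R2}. So $\Phi$ is defined on $\tE$.

\emph{The cubic relations.} Suppose first that the $q_i$ come from a curve with $\sigma^2\neq\bar\sigma^2$. Let $\pi$ be a polynomial such that $\pi(d_1,d_2,\dots)$ vanishes on all wheels, and put $\widehat\pi=\pi(\operatorname{ad}H_1,\operatorname{ad}H_2,\dots)$. By Lemma \ref{lem:ann} we have $\widehat\pi(S_k)\in\tE_{\le2}$. This element vanishes in $\E$. By Theorem \ref{thm:pres}, it therefore vanishes in $\tE$.

For $\la\in\Z^n$ let
\[
Z_\la=\{sq_1^jx_i^{\operatorname{sgn}\la_i}\mid1\le i\le n,\ 0\le j<|\la_i|\}.
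\]
Then $[\Phi(H_r),\tau^\la]=d_r(Z_\la)\tau^\la$. So the coefficient of $\tau^\la$ in $\Phi(S_k)$ is annihilated by $\pi(d_1(Z_\la),d_2(Z_\la),\dots)$. By Lemma \ref{lem:wheel}(2), this coefficient is zero provided that, for some value of $x$, we have $Z_\la-Z_\la^{-1}\neq W-W^{-1}$ for all wheels $W$.

The consecutive ratios of a wheel, ordered by modulus, are $\sigma$ and $\bar\sigma$ in some order. So a wheel is never a geometric progression. In particular $W\ne W^{-1}$, which settles $\la=0$. For $\la\neq0$, take the moduli of the $x_i^{\operatorname{sgn}\la_i}$ with $\la_i\ne0$ very large and very far apart. An equality of divisors would force $W=Z_\la$, with just one $\la_i$ nonzero. Then $W$ would be a geometric progression. Hence $\Phi(S_k)=0$.

Finally, $\Phi(S_k)=0$ is an identity of rational functions in $s,t,\xi,x$. For an ordinary curve, $\sigma$ and $\bar\sigma$ are multiplicatively independent. The pairs $(q_1,q_2)=(\sigma^m,\bar\sigma^m)$ given by extending the base field are then Zariski dense, so the identity holds for all parameters. \qed

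\subsection{The stable limit}
For a partition $\la$ with at most $n$ parts, put
\[
c_\la=\prod_i\frac{\prod_{j=1}^4(a_jx_i)_{\la_i}}{(x_i^2)_{2\la_i}}
\prod_{i<j}\frac{(tx_ix_j)_{\la_i+\la_j}\,(tx_i/x_j)_{\la_i-\la_j}}{(x_ix_j)_{\la_i+\la_j}\,(x_i/x_j)_{\la_i-\la_j}} .
\]
Here $(y)_m=\prod_{j=0}^{m-1}(1-q_1^jy)$, and $a_j=-s\xi_j$ are the Askey-Wilson parameters. For $u\in\cX$ we have $V_u=\beta(1-t)A_u$, where
\[
A_u=\frac{\prod_{j=1}^4(1-a_ju)}{(1-u^2)(1-q_1u^2)}\prod_{u'\in\cX\setminus\{u^{\pm1}\}}\frac{1-tuu'}{1-uu'}.
\]
Let $f$ be a Laurent polynomial in $m\le n$ variables. Multiplying out $A_{x_1}\tau_{x_1}\cdots A_{x_m}\tau_{x_m}$ shows that the coefficient of $\tau^{(1^m)}$ in $\Phi(B[f])$ is a nonzero constant times
\begin{equation}\label{eq:top}
c_{(1^m)}\Sym\Big(f(sx_1,\dots,sx_m)\prod_{a<b\le m}\frac{(x_a-q_2x_b)(x_a-q_3x_b)}{(x_a-x_b)(x_b-q_1x_a)}\Big).
\end{equation}

\begin{theorem}\label{thm:faithful}
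Assume $\sigma^2\neq\bar\sigma^2$, and let $0\neq h\in\cE_X$. Then $\Phi_n^\xi(h)\neq0$ for all $\xi$ and all large $n$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:pres}, $h$ has a nonzero top component $\sum_jh_j\otimes b[f_j]$ in some $P\otimes F_m/J_m$. Choose $N$ with all $h_j\in\C[H_1,\dots,H_N]$, and let $n\ge m+N$. By \eqref{eq:top}, the coefficient of $\tau^{(1^m)}$ in $\Phi(h)$ is a nonzero rational function times
\[
\sum_j\Phi(h_j)\,\sh(b[f_j])(sx_1,\dots,sx_m).
\]
This is nonzero. Indeed, $\sh$ is injective on $F_m/J_m$, and $\Phi(H_1),\dots,\Phi(H_N)$ are algebraically independent over $\C(x_1,\dots,x_m)$ by \eqref{eq:Hr}.
\end{proof}

\subsection{The Koornwinder operator and triality}
Put
\[
D[f]=\sum_{u\in\cX}f(su)A_u(\tau_u-1)\qquad(f\in\C[z^{\pm1}]).
\]
Thus $D[1]$ is Koornwinder's operator \cite{Ko92}. At the two poles $y$ of $V$ with $q_3y^2=1$, the product over $\cX$ in $V$ equals $t^n$. So \eqref{eq:res} gives
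\begin{equation}\label{eq:BD}
\Phi(B[f])=\beta(1-t)D[f]+(\CT_0-\CT_\infty)(fV)+\frac{q_3}{2\delta}\sum_{q_3y^2=1}f(y)\prod_j(1+\xi_jy).
\end{equation}
Let $e_j$ be the elementary symmetric polynomials in $\xi_1,\dots,\xi_4$. The vector and half-spin characters of $\mathrm{Spin}(8)$ are
\[
\chi_0=\sum_j(\xi_j+\xi_j^{-1}),\qquad\chi_+=\frac{1+e_2+e_4}\delta,\qquad\chi_-=\frac{e_1+e_3}{\delta}.
\]
Expanding $\Theta^\xi$, and taking $f=1$ and $f=z$ in \eqref{eq:BD}, we find
\begin{align}
\Phi(\Theta_1)&=\chi_0+s(1-q_2)(1-q_3)p_1,\label{eq:T1}\\
\Phi(B_0)&=\chi_++\beta(1-t)D[1]+\beta(1-t^n)(1+q_3^{-1}\delta^2t^n),\label{eq:B0}\\
\Phi(B_1)&=\chi_-+\beta(1-t)D[z]\label{eq:B1}\\
&\qquad+(q_3^{-1}-1)\delta\Big((1-t^n)\sum_j\xi_j^{-1}-s(1-q_2)t^np_1\Big).\notag
\end{align}

\begin{theorem}\label{thm:ab}
The characters $\Phi_0^\xi$, $\xi\in\T$, identify the abelianization of $\E$ with the complexified representation ring of $\mathrm{Spin}(8)$. When $\E=\cE_X$, the group $PGL_2(\Z)$ acts on it by triality.
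\end{theorem}

\begin{proof}
For $n=0$, the generators $\Theta_1,B_0,B_1,\Theta_2$ go to $\chi_0,\chi_+,\chi_-$ and $\chi_{\rm ad}+1+q_1+q_2+q_3$, where $\chi_{\rm ad}$ is the adjoint character. The four fundamental characters freely generate the representation ring, which proves the first claim. In the abelianization $B_{k+2}=B_k$. By Proposition \ref{prop:FM}, $\theta$ exchanges $\chi_+$ and $\chi_-$, while $\ep$ exchanges $\chi_0$ and $\chi_+$. Each fixes the other two fundamental characters.
\end{proof}

\section{Double affine Hecke algebras of type $C^\vee C_n$}\label{sec:DAHA}

In this section we determine the image of $\Phi_n^\xi$ for $n\ge1$, and compare the symmetries of the two sides.

\subsection{The spherical DAHA}\label{subsec:DAHA}
We recall the required facts from \cite{No95,Sa99,St00,Mac03}. Our $x_i$ is Sahi's $X_i^{-1}$. Choose $k_0,l_0,k_n,l_n$ with
\[
(a_1,a_2,a_3,a_4)=(k_nl_n,\,-k_n/l_n,\,sk_0l_0,\,-sk_0/l_0),\qquad\alpha:=k_0k_n=-s\delta.
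\]
Put $k_i=t^{1/2}$ for $0<i<n$. The affine Weyl group is generated by $\mathsf s_0:x_1\mapsto (q_1x_1)^{-1}$, the transpositions $\mathsf s_i$ of $x_i,x_{i+1}$, and $\mathsf s_n:x_n\mapsto x_n^{-1}$. Put $W_0=\langle\mathsf s_1,\dots,\mathsf s_n\rangle$. The DAHA $\mathbf H^\xi_n$, in its faithful polynomial representation, is generated by the $x_i^{\pm1}$ and the operators $T_i=k_i+k_i^{-1}\varphi_i(\mathsf s_i-1)$, where
\[
\varphi_0=\frac{(1-a_3x_1)(1-a_4x_1)}{1-q_1x_1^2},\quad
\varphi_i=\frac{1-tx_{i+1}/x_i}{1-x_{i+1}/x_i},\quad
\varphi_n=\frac{(1-a_1/x_n)(1-a_2/x_n)}{1-x_n^{-2}}.
\]
It is free over $\C[x^{\pm1}]$, with basis $T_w$ indexed by the affine Weyl group.

Put $\nu_i=(1-a_1a_2t^{i-1})(1-t^i)/(1-t)$, and assume $\nu_1\cdots\nu_n\neq0$. The symmetrizing idempotent of the finite Hecke algebra is
\[
\be=\frac1{\nu_1\cdots\nu_n}\sum_{w\in W_0}w\circ\Delta,\qquad
\Delta=\prod_i\frac{(1-a_1x_i)(1-a_2x_i)}{1-x_i^2}\prod_{i<j}\prod_\pm\frac{1-tx_ix_j^{\pm1}}{1-x_ix_j^{\pm1}}.
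\]
Its action on $\C[x^{\pm1}]^{W_0}$ identifies $\SH_n^\xi=\be\mathbf H_n^\xi\be$ with a subalgebra of $\mathbb D_n^{W_0}$. Summing first over the stabilizer of $x_1$, we get
\begin{equation}\label{eq:DT}
D[f]=\nu_n\,\be f(sx_1)(k_0T_0-k_0^2)\be .
\end{equation}

Let $Y_i=T_i\cdots T_{n-1}T_nT_{n-1}\cdots T_0T_1^{-1}\cdots T_{i-1}^{-1}$. Noumi's theorem states that, on symmetric Laurent polynomials,
\begin{equation}\label{eq:Noumi}
\alpha t^{n-1}p_1(Y)=D[1]+(1+\alpha^2t^{n-1})\frac{1-t^n}{1-t}.
\end{equation}
Let $\xi^*$ be obtained by exchanging $k_0$ and $l_n$. Sahi's duality is an anti-isomorphism $\varpi:\mathbf H_n^\xi\to\mathbf H_n^{\xi^*}$ which fixes $T_1,\dots,T_n$ and exchanges $x_i$ with $Y_i$. It therefore fixes $\be$ and $x_1T_0=x_1(T_1\cdots T_n\cdots T_1)^{-1}Y_1$.

\subsection{Surjectivity}
Order $\Z^n$ by comparing $(\sum_i\la_i,\la_1,\dots,\la_n)$ lexicographically. This order is compatible with addition, and only finitely many partitions precede a given one. Let $W_\la\subset W_0$ be the stabilizer of $\la$.

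\begin{lemma}\label{lem:lead}
The leading term of a nonzero element of $\SH_n^\xi$ has the form $fc_\la\tau^\la$, where $\la$ is a partition and $f\in\C[x^{\pm1}]^{W_\la}$.
\end{lemma}

\begin{proof}
For a partition $\la$, let $w_\la\in\tau^\la W_0$ be the shortest element of $W_0\tau^\la W_0$. The Bernstein relations show that $\SH_n^\xi$ is spanned by the elements $\be fT_{w_\la}\be$ with $f\in\C[x^{\pm1}]$. Let $\be_\la$ be the symmetrizer for $W_\la$. Then $T_{w_\la}\be=\be_\la T_{w_\la}\be$ and $\be_\la f\be_\la=\be_\la(f)\be_\la$. So we may take $f$ to be $W_\la$-invariant.

The coefficient of $w_\la$ in $T_{w_\la}$ is a product of conjugates of the $\varphi_i$, one for each wall strictly separating $0$ from $\la$. It equals $c_\la/\Delta^\la$, where $\Delta^\la$ collects the factors of $\Delta$ for the roots not orthogonal to $\la$. The other terms of $T_{w_\la}$ lie in double cosets of smaller partitions. By the formula for $\be$, the leading term of $\be fT_{w_\la}\be$ is
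\[
(\nu_1\cdots\nu_n)^{-1}\Big(\sum_{w\in W_\la}w(\Delta/\Delta^\la)\Big)fc_\la\tau^\la.
\]
The sum in parentheses is the Poincar\'e polynomial of $W_\la$, a nonzero constant.
\end{proof}

\begin{theorem}\label{thm:onto}
We have $\Phi_n^\xi(\E)\subset\SH_n^\xi$. Equality holds if $q_2^iq_3^j\neq1$ for all $i,j\ge0$ with $0<i+j\le n$. In particular, it holds for the parameters of an ordinary elliptic curve.
\end{theorem}

\begin{proof}
The inclusion follows from \eqref{eq:Hr}, \eqref{eq:BD} and \eqref{eq:DT}, since the constant terms in \eqref{eq:BD} are symmetric Laurent polynomials. By \eqref{eq:Hr}, the image contains $\C[x^{\pm1}]^{W_0}$.

Let $m\le n$, and take $f=f_1\prod_{a<b}(z_b-q_1z_a)$ in $m$ variables. This factor kills every term $\tau_{x_{i_1}}\cdots\tau_{x_{i_m}}$ of $\Phi(B[f])$ with a repeated index. So no exponent larger than $(1^m)$ occurs. By \eqref{eq:top}, the coefficients of $c_{(1^m)}\tau^{(1^m)}$ obtained in this way are the elements
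\[
\Sym\Big(\frac{f_2\,Q}{\prod_{a<b}(x_a-x_b)}\Big),\qquad Q=\prod_{a<b\le m}(x_a-q_2x_b)(x_a-q_3x_b),
\]
with $f_2$ an arbitrary Laurent polynomial. They form an ideal of $\Lambda_m=\C[x_1^{\pm1},\dots,x_m^{\pm1}]^{\mathfrak S_m}$.

We claim that it is the unit ideal. The pairing $(f_2,f_3)\mapsto\Sym(f_2f_3/\prod_{a<b}(x_a-x_b))$ is perfect over $\Lambda_m$. So if the ideal vanished at a point, then $Q$ would vanish at every ordering of its coordinates. Draw an arrow $a\to b$ when $x_a\in\{q_2x_b,q_3x_b\}$. By hypothesis this graph has no oriented cycle. Hence $Q\neq0$ for some ordering, and the claim follows.

Now let $\la$ have columns of lengths $m_1\ge m_2\ge\cdots$. We multiply the operators just constructed in this order, and use $c_\mu\tau^\mu(c_{\mu'})=c_{\mu+\mu'}$. This realizes the leading term $fc_\la\tau^\la$ for every nonzero $f$ in the span of $\C[x^{\pm1}]^{W_0}\Lambda_{m_1}\Lambda_{m_2}\cdots$. Considering power sums shows that this span is $\C[x^{\pm1}]^{W_\la}$. Equality follows from Lemma \ref{lem:lead} by induction on the leading exponent.

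For an ordinary curve, any two of the $q_i$ are multiplicatively independent.
\end{proof}

\subsection{Duality}
Let $\xi'=(\xi_1,\xi_2,\xi_3,\xi_4^{-1};\delta/\xi_4)$ and $\psi(z)=\frac{\xi_4+z}{z(1+\xi_4z)}$. Since $\psi(z)\psi(z^{-1})=1$, there is an automorphism $\Gamma$ of $\mathbb D_n$ which fixes functions and sends $\tau_u$ to $\psi(su)\tau_u$ for $u\in\cX$. Formally, it is conjugation by the Gaussian $\prod_{u\in\cX}(a_4u)_\infty$.

\begin{theorem}\label{thm:dual}
Assume $\sigma^2\neq\bar\sigma^2$. On $\cE_X$ we have
\[
\Phi_n^{\xi'}=\Gamma\circ\Phi_n^\xi\circ\theta,\qquad\Phi_n^{\xi^*}\circ\ep=\varpi\circ\Phi_n^\xi .
\]
\end{theorem}

\begin{proof}
Replacing $\xi$ by $\xi'$ does not change $\Theta^\xi$. It multiplies $V_u$ by $z_u\psi(z_u)$ for $u\in\cX$, and $V_\pm$ by $\pm1$. This proves the first identity.

For the second, we compare the homomorphisms $\Phi=\Phi_n^\xi$ and $\Psi=\varpi^{-1}\circ\Phi_n^{\xi^*}\circ\ep$. With $\{y\}=y-y^{-1}$, we have
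\begin{gather*}
-\chi_0=\{l_n\}\{k_n/s\}+\{l_0\}\{k_0\},\qquad
-\chi_+=\{k_0\}\{k_n/s\}+\{l_0\}\{l_n\},\\
-\chi_-=\{l_0\}\{k_n/s\}+\{k_0\}\{l_n\}.
\end{gather*}
So $\xi\mapsto\xi^*$ exchanges $\chi_0,\chi_+$ and fixes $\chi_-$. By \eqref{eq:B0} and \eqref{eq:Noumi},
\[
\Phi(B_0)=\chi_++s(1-q_2)(1-q_3)p_1(Y).
\]
Comparison with \eqref{eq:T1} shows that $\Psi=\Phi$ on $B_0$ and $\Theta_1$.

Next, apply \eqref{eq:res} to $\frac{z(1-a_1z)(1-a_2z)}{1-tz^2}\prod_{u\in\cX}\frac{1-tzu}{1-zu}$. This gives
\[
(1-t)\nu_n\,\be x_1\be=t^{n-1}\big(a_1a_2t^n(1-q_2)p_1+(1-t^n)(a_1+a_2)\big).
\]
We substitute this and \eqref{eq:DT} into \eqref{eq:B1}. The terms in $p_1$ cancel, leaving
\[
\Phi(B_1)=\chi_-+s\beta k_0(1-t)\nu_n\,\be x_1T_0\be+(q_3^{-1}-1)(1-t^n)\,\delta(\xi_3^{-1}+\xi_4^{-1}).
\]
The scalars $\nu_n$, $\beta k_0=-s(1-q_3)/(k_nt^n)$ and $\delta(\xi_3^{-1}+\xi_4^{-1})=-k_n\{l_0\}/s$ involve neither $k_0$ nor $l_n$. Hence $\Psi(B_1)=\Phi(B_1)$. By \eqref{R1}, it follows that $\Psi=\Phi$ on all $B_k$.

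Now $\Psi(H_r)-\Phi(H_r)$ commutes with $p_1$, so it is a rational function. It also commutes with $\Phi(B_0)$, so it is shift invariant and hence constant. Therefore $\Psi(\Theta(z))=(1+\phi(z))\Theta^\xi(z;x)$ for some $\phi\in z^2\C[[z]]$. Write
\[
\phi(z)\,g(z,z^{-1})\,\Theta^\xi(z;x)=\sum_{j\ge-1}\phi_jz^j.
\]
Here $\phi_{-1}$ is a scalar. Subtracting the images of \eqref{R2} under $\Psi$ and $\Phi$ gives $\phi_j+\phi_{-j}=0$ for all $j$. So the series equals $\phi_{-1}(z^{-1}-z)$, which is independent of $x$. Since $\Theta^\xi(z;x)$ depends on $x$, we must have $\phi=0$. Thus $\Psi=\Phi$.
\end{proof}

For generic $\xi$, the Koornwinder polynomials $P_\la$ satisfy $f(Y)P_\la=f(y_\la)P_\la$ for all $f\in\C[x^{\pm1}]^{W_0}$, where $y_\la=(\alpha t^{n-i}q_1^{\la_i})_{1\le i\le n}$ \cite{No95,Sa99}. On the Hall algebra side, $v^r\ep(\Theta_r)$ is the sum of the semistable bundles of rank $r$ and degree zero with commutative endomorphism ring. Theorem \ref{thm:dual} therefore gives the following.

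\begin{corollary}\label{cor:eigen}
These sums of semistable bundles act diagonally on the Koornwinder polynomials:
\[
\Phi_n^\xi\big(\ep(\Theta(z))\big)\,P_\la=\Theta^{\xi^*}(z;y_\la)\,P_\la .
\]
\end{corollary}

\end{document}
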